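\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\M{{\mathcal M}}
\def\Sc{{\mathcal S}}
\def\hgt{\operatorname{ht}}

\begin{document}

\title[The twentieth moment of the zeta function]{Decouplings for curves and the twentieth moment of the Riemann zeta function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the twentieth moment of the Riemann zeta function on the critical line is $O_\epsilon(T^{3+\epsilon})$. This continues the sequence that starts with the fourth moment of Hardy and Littlewood and the twelfth moment of Heath-Brown. The proof uses the $l^2$ decoupling for the moment curve in $\R^4$ twice: first for a family of logarithmic phases, and then on the space of affine planar lattices.
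\end{abstract}
\maketitle

\section{Statements of results}

For $A>0$ and $T\ge 2$ let
$$\M_A(T)=\int_0^T|\zeta(\tfrac12+it)|^Adt.$$
The Lindel\"of hypothesis amounts to the bound $\M_A(T)\lesssim_\epsilon T^{1+\epsilon}$ for all $A$. The two basic unconditional estimates are
\begin{equation}
\label{classical}
\M_4(T)\lesssim_\epsilon T^{1+\epsilon},\qquad \M_{12}(T)\lesssim_\epsilon T^{2+\epsilon}.
\end{equation}
The first is due to Hardy and Littlewood. The second was proved by Heath-Brown \cite{HB1} in 1978.

Throughout, $\lesssim$ is an inequality up to a constant factor, and $\sim$ means that it holds in both directions. Estimates that involve $\epsilon$ are asserted for each $\epsilon>0$. We put $e(z)=e^{2\pi iz}$ and $\T=\R/\Z$. For real $\alpha$, $\|\alpha\|$ is the distance from $\alpha$ to $\Z$.

Our main result adds a third estimate to \eqref{classical}.

\begin{theorem}
\label{main}
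For $T\ge 2$ we have
$$\int_0^T|\zeta(\tfrac12+it)|^{20}dt\lesssim_\epsilon T^{3+\epsilon}.$$
\end{theorem}

Thus the set of $t\in[0,T]$ with $|\zeta(\frac12+it)|\ge V$ has measure $O_\epsilon(T^{3+\epsilon}V^{-20})$. The bounds coming from \eqref{classical} are $T^{1+\epsilon}V^{-4}$ and $T^{2+\epsilon}V^{-12}$. All three agree at $V=T^{1/8}$, and for larger $V$ the new one is the strongest. For comparison, the twelfth moment and Bourgain's estimate $|\zeta(\frac12+it)|\lesssim_\epsilon t^{13/84+\epsilon}$ from \cite{Bo} give $\M_{20}(T)\lesssim_\epsilon T^{68/21+\epsilon}$. This can be refined slightly by means of exponent pairs, see \cite[Chapter 8]{Iv} and \cite{TY}.

\begin{corollary}
\label{cor}
(a) If $4\le A\le 20$ then $\M_A(T)\lesssim_\epsilon T^{1+\frac{A-4}{8}+\epsilon}$.

(b) We have $|\zeta(\frac12+it)|\lesssim_\epsilon t^{\frac3{20}+\epsilon}$ for $t\ge2$, and $\M_A(T)\lesssim_{\epsilon,A} T^{\frac{3A}{20}+\epsilon}$ for $A\ge 20$.

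(c) If $4\le A\le \frac{28}3$ then
$$\int_0^T|\zeta(\tfrac34-\tfrac1A+it)|^Adt\lesssim_\epsilon T^{1+\epsilon}.$$
In particular, the error term in the asymptotic formula for $\sum_{n\le x}d_9(n)$ is $O_\epsilon(x^{23/36+\epsilon})$.
\end{corollary}

Part (a) was known for $A\le 12$, and part (c) for $A\le 8$ \cite{HB2}. Part (b) is related to Theorem \ref{main} in the same way as Weyl's exponent $\frac16$ is related to the twelfth moment. The number $\frac3{20}$ is what the method of Bombieri and Iwaniec \cite{BI} would give if both of its spacing problems were solved optimally. We refer to \cite{Hu2} for that method.

\bigskip

In \cite{BD}, Bourgain and Demeter proved the $l^2$ decoupling for nondegenerate curves in $\R^n$ in the range $p\le 4n-2$. They suggested that the correct endpoint is $n(n+1)$, and they discussed the role of such inequalities in the study of the zeta function. The endpoint was reached by Bourgain, Demeter and Guth \cite{BDG}. For $n=4$ it equals $20$. Bourgain's argument in \cite{Bo} also rests on a curve in $\R^4$, but only with the exponent $12$, which is the critical one for the mean value that arises there. We will show how to make use of the full exponent $20$. The case $n=4$ of \cite{BDG} is the only deep input in the proof of Theorem \ref{main}.

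The main step is an estimate for cubic Weyl sums. For $H\ge1$ define
$$h_H(s)=\max_{(q,b)\in\Z^2\setminus\{0\}}\Big(\frac{|q|}H+H|qs-b|\Big)^{-1}.$$
This function has mean value $\sim1$, and it is large only near fractions with denominator much smaller than $H$. For $N\ge 1$ and real valued $\phi\in C^2([-2N,2N])$ we write
$$F_N(\phi)=\max_{I\subset[-N,N]}\Big|\sum_{n\in I}e(\phi(n))\Big|,\qquad w_N(\phi)=\int_{-2N}^{2N}h_H(\phi''(v))dv,$$
where the maximum is over intervals.

\begin{theorem}
\label{cubic}
Let $1\le H\le N$ and $c_x(v)=x_1v+x_2v^2+x_3v^3$. Then
$$H^3\int_{\T^2\times[H^{-3},2H^{-3}]}\frac{F_N(c_x)^{20}}{w_N(c_x)^{9}}\,dx\lesssim_\epsilon N^{1+\epsilon}\Big(1+\frac{N^4}{H^6}\Big).$$
\end{theorem}

The typical size of $w_N$ is $N$. So if $N^{-3}\le x_3\le N^{-2}$, then away from the major arcs cubic sums have square root cancellation in $L^{20}$. The cubic case of Vinogradov's mean value theorem only reaches $L^{12}$. The extra dimension appears when we view a cubic sum as a theta function on the space of affine lattices.

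Section \ref{sec:theta} contains the $L^{20}$ estimate on that space, and Section \ref{sec:cubic} deduces Theorem \ref{cubic}. In Section \ref{sec:log} we decouple the sums $\sum n^{it}$ into cubic sums. There $t$ is one of the variables in which we decouple, which is why we obtain a moment. Theorem \ref{main} and Corollary \ref{cor} are proved in Section \ref{sec:zeta}.

Several of our tools have a history. Modular transformations of short cubic sums are the basis of \cite{BI}. The description of quadratic sums as automorphic functions follows Marklof \cite{Ma}. Averaging over shifts of the summation variable is Vinogradov's device. For smooth phases see Heath-Brown \cite{HB3} and the recent work of Wang \cite{Wa}. Decoupling a nonlinear family by freezing its coefficients, one scale at a time, was done by Beltran, Hickman and Sogge \cite{BHS}. Our use of weights is a form of the refined decoupling from \cite{GIOW}, see also \cite{CLPY}.

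\section{Decouplings for theta sums}
\label{sec:theta}

We fix a smooth $\chi$ supported in $[-1,1]$ with $\sum_{j\in\Z}\chi(\xi-j)=1$, and a smooth $\chi_0$ supported in $[-2,2]$ which equals $1$ on $[-1,1]$. For $y\in\R^4$ let
$$P_y(\xi)=y_1\xi+y_2\xi^2+y_3\xi^3+y_4\xi^4.$$

\subsection{A weighted decoupling for the moment curve}

Let
$$\omega_B(y)=B^{-16}(1+|y|B^{-4})^{-400},\qquad {\mathcal E}_Ju(y)=\int_Ju(\xi)e(P_y(\xi))d\xi.$$
The case $n=4$ of \cite[Theorem 1.2]{BDG} says that for each integer $B\ge1$ and each integrable $u$
\begin{equation}
\label{BDG}
\|{\mathcal E}_{[0,1]}u\|_{L^{20}(\omega_B)}\lesssim_\epsilon B^\epsilon\Big(\sum_J\|{\mathcal E}_Ju\|_{L^{20}(\omega_B)}^2\Big)^{1/2},
\end{equation}
where $J$ runs over the partition of $[0,1]$ into intervals of length $1/B$.

\begin{lemma}
\label{dec}
Let $B\ge1$. For $|j|\le 3B$ let $u_j$ be a distribution of order at most $3$, supported in $[\frac{j-1}B,\frac{j+1}B]$, and let $f_j(y)=\langle u_j,e(P_y)\rangle$. Then for all positive numbers $w_j$
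$$\Big(\sum_jw_j\Big)^{-9}\int\Big|\sum_jf_j\Big|^{20}\omega_B\lesssim_\epsilon B^\epsilon\sum_jw_j^{-9}\int|f_j|^{20}\omega_B.$$
\end{lemma}
\begin{proof}
If we mollify $u_j$, the corresponding functions converge pointwise to $f_j$ and are dominated by a multiple of $(1+|y|)^3$. So we may assume that $u_j$ is a smooth function supported in $[\frac{2j-3}{2B},\frac{2j+3}{2B}]$. When $j$ runs over one residue class modulo $3$, these intervals partition a subinterval of $[-5,5]$ of length $\sim1$ into $\sim B$ equal parts. We map this subinterval affinely onto $[0,1]$. This changes $y$ by a linear map which is bounded and has a bounded inverse. Hence \eqref{BDG} gives
$$\int\Big|\sum_jf_j\Big|^{20}\omega_B\lesssim_\epsilon B^\epsilon\Big(\sum_j\|f_j\|^2_{L^{20}(\omega_B)}\Big)^{10}.$$
It remains to use H\"older's inequality in the form $(\sum z_j^2)^{10}\le(\sum w_j)^9\sum w_j^{-9}z_j^{20}$.
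\end{proof}

\subsection{Theta sums along a parabola}

Let us first explain where the curve in $\R^4$ comes from. In the phase plane with coordinates $(v,p)$, the function $e(v^3/3)$ is concentrated on the parabola $p=v^2$. The area preserving affine maps of this plane are generated by the Hamiltonians $v,\,v^2,\,p,\,vp,\,p^2$. The combination $p-v^2$ slides the parabola along itself. The other four restrict to $v,v^2,v^3,v^4$. So a small affine map acts on $e(v^3/3)$ nearly as multiplication by a quartic phase. Averaging over lattices then supplies the averaging needed in \eqref{BDG}, and it does so at every scale.

\medskip

Let $G$ be the group of affine maps of $\R^2$ with determinant one, and let $\bar g$ be the linear part of $g\in G$. Write $D=\frac1{2\pi i}\frac d{dv}$, and let $\Sc$ be the Schwartz space on $\R$. To each $g\in G$ there corresponds a unitary operator $\pi(g)$ on $L^2(\R)$ which preserves $\Sc$, and for which $\pi(g)^{-1}v\,\pi(g)$ and $\pi(g)^{-1}D\,\pi(g)$ are the two components of $g(v,D)$. It is unique up to a unimodular factor, and up to such factors $\pi$ is a representation. See \cite[Chapter 4]{Fo}. We will ignore these factors. We need the following elements of $G$, listed with their action on $W\in\Sc$:
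\begin{align*}
m(\alpha,\beta)&:(v,p)\mapsto(v,\,p+\alpha+2\beta v), & W&\mapsto e(\alpha v+\beta v^2)W(v),\\
d(r)&:(v,p)\mapsto(rv,\,p/r), & W&\mapsto r^{-1/2}W(v/r),\\
\nu(z)&:(v,p)\mapsto(v+2zp,\,p), & W&\mapsto e(-zD^2)W,\\
\tau(s)&:(v,p)\mapsto(v+s,\,p+2sv+s^2), & W&\mapsto e(sv^2-s^2v+\tfrac{s^3}3)W(v-s).
\end{align*}

Let $\theta(W)=\sum_{n\in\Z}W(n)$. Let $\Gamma$ be the group generated by the integer translations, by $m(\frac12,\frac12)$ and by the rotation through a right angle. It has finite index in $SL_2(\Z)\ltimes\frac12\Z^2$, and its linear parts form all of $SL_2(\Z)$. Since $n^2+n$ is even and the rotation acts as the Fourier transform, Poisson summation shows that $|\theta(\pi(\gamma)W)|=|\theta(W)|$ for $\gamma\in\Gamma$. Thus $|\theta(\pi(g)W)|$ is a function on $X=\Gamma\backslash G$. We equip $X$ with the Haar measure $dg$, which is invariant under right translations.

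The height of $g\in X$ is
$$\hgt(g)=\max_{n\in\Z^2\setminus\{0\}}|\bar g^{-1}n|^{-1}.$$
Clearly $\hgt(g)\gtrsim1$ and $\hgt(gg')\le\|\bar g'\|_{op}\hgt(g)$. We also have
\begin{equation}
\label{height}
\int_X\hgt(g)\,dg<\infty,\qquad|\theta(\pi(g)W)|\lesssim\hgt(g)^{1/2}\sum_{i+j\le3}\|v^iD^jW\|_2.
\end{equation}
Indeed, by reduction theory each point of $X$ has a representative $g_1m(0,\beta)d(r)g_2$, where $g_1$ is a bounded translation, $|\beta|\le1$, $g_2$ is a rotation and $r=1/\hgt(g)$. In these coordinates the density of $dg$ is a multiple of $r$, which proves the first claim. Rotations change the norm in \eqref{height} by a bounded factor, and this norm controls $\sup_v(1+|v|)^2|W(v)|$. The second claim follows, since $r\lesssim1$.

For $L\ge1$ and $a\in\Sc$ let
$$W_{L,a}(v)=a(v/L)\,e(v^3/3),\qquad\Theta_L(a,g)=|\theta(\pi(g)W_{L,a})|.$$
Note that
\begin{equation}
\label{slide}
\pi(\tau(s))W_{L,a}=W_{L,\,a(\cdot-s/L)}.
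\end{equation}
We write $a=O_\Sc(\eta)$ if $a/\eta$ stays in a bounded subset of $\Sc$.

Fix $E\ge10$. All constants in this section may depend on $E$. Define
$$[a]=\max_{i\le2}\sup_\xi(1+|\xi|)^E|a^{(i)}(\xi)|,\qquad\Theta_L^*(g)=\sup_{a\in\Sc,\,[a]\le1}\Theta_L(a,g),$$
$$\rho_L(g)=\int_\R\hgt(g\tau(s))\Big(1+\frac{|s|}L\Big)^{-E}ds,\qquad\|f\|_{(L)}=\Big(\int_X|f|^{20}\rho_L^{-9}\,dg\Big)^{1/20}.$$
The goal of this section is the following estimate.

\begin{theorem}
\label{lattice}
For $L\ge1$ we have $\|\Theta_L^*\|_{(L)}^{20}\lesssim_\epsilon L^{1+\epsilon}$.
\end{theorem}

We start with the properties of the weight.

\begin{lemma}
\label{weight}
(a) We have $\rho_L(g)\gtrsim\hgt(g)$ and $\rho_L(g\tau(s))\le(1+|s|/L)^E\rho_L(g)$.

(b) If $1\le B\le L$ then $\sum_{|j|\le3B}\rho_{L/B}(g\tau(jL/B))\lesssim\rho_L(g)$.

(c) We have $\rho_L(g\kappa)\sim\rho_L(g)$ whenever
\begin{equation}
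\label{small}
\bar\kappa=\begin{pmatrix}1+O(L^{-2})&O(L^{-3})\\O(L^{-1})&1+O(L^{-2})\end{pmatrix}.
\end{equation}
\end{lemma}
\begin{proof}
Part (a) is immediate. Part (b) follows from
$$\sum_{|j|\le3B}(1+|Bs/L-j|)^{-E}\lesssim(1+|s|/L)^{-E}.$$
For (c), the linear part of $\tau(-s)\kappa\tau(s)$ has norm $O(1+|s|L^{-2}+s^2L^{-3})$. Hence $\hgt(g\kappa\tau(s))\lesssim\hgt(g\tau(s))$ for $|s|\le L^{3/2}$. The other values of $s$ contribute to $\rho_L(g\kappa)$ at most a multiple of
$$\hgt(g)\int_{|s|>L^{3/2}}|s|\,(L/|s|)^Eds\lesssim\hgt(g)\lesssim\rho_L(g).$$
The reverse inequality follows since $\kappa^{-1}$ also satisfies \eqref{small}.
\end{proof}

Let $K(L)=\|\Theta_L(\chi_0,\cdot)\|_{(L)}$. By \eqref{height} and Lemma \ref{weight}(a), there is a constant $C$ with
\begin{equation}
\label{apriori}
K(L)\lesssim L^C.
\end{equation}

\begin{lemma}
\label{maximal}
We have $\|\Theta_L^*\|_{(L)}\lesssim K(L)$.
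\end{lemma}
\begin{proof}
Let $[a]\le1$. Fourier inversion for the functions $a\chi(\cdot-j)$ gives
$$a(\xi)=\sum_{j\in\Z}\int c_j(\alpha)e(\alpha\xi)\chi_0(\xi-j)d\alpha,\qquad|c_j(\alpha)|\lesssim(1+|j|)^{-E}(1+|\alpha|)^{-2}.$$
Put $g_{j,\alpha}=m(\alpha/L,0)\tau(jL)$. By \eqref{slide},
$$\Theta_L^*(g)\lesssim\sum_j\int(1+|j|)^{-E}(1+|\alpha|)^{-2}\,\Theta_L(\chi_0,gg_{j,\alpha})\,d\alpha.$$
Since $m(\alpha/L,0)$ is a translation, $\rho_L(gg_{j,\alpha})\le(1+|j|)^E\rho_L(g)$. By right invariance, the function $g\mapsto\Theta_L(\chi_0,gg_{j,\alpha})$ has norm at most $(1+|j|)^{9E/20}K(L)$. We conclude with Minkowski's inequality.
\end{proof}

The next two lemmas show that a quartic phase can be absorbed into the lattice.

\begin{lemma}
\label{shear}
For $y\in\R$ define the operator $U_y$ by
$$\pi(\nu(yL^{-4}))W_{L,\,e(y\xi^4)a}=W_{L,\,U_ya}.$$
If $|y|\le L$ and $a=O_\Sc(1)$, then $U_ya=a+O_\Sc(L^{-1})$.
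\end{lemma}
\begin{proof}
Let $\delta=L^{-3}$, $D_\xi=\frac1{2\pi i}\frac d{d\xi}$ and $Q=\xi^2+\delta D_\xi$. Then $L^{-2}DW_{L,a}=W_{L,Qa}$. Therefore $U_y=e(-yQ^2)e(y\xi^4)$, which is a unitary operator. Let
$$Q_y=e(-y\xi^4)\,Q\,e(y\xi^4)=\xi^2+4y\delta\xi^3+\delta D_\xi.$$
Since $[Q,\xi]=\frac\delta{2\pi i}$, we have
$$U_y^{-1}QU_y=Q_y,\qquad U_y^{-1}\xi\,U_y=\xi+2y\delta Q_y.$$
As $D_\xi=\delta^{-1}(Q-\xi^2)$, it follows that
$$U_y^{-1}D_\xi U_y=D_\xi-16y^2\delta\xi^4-2y\delta(\xi D_\xi+D_\xi\xi)-4y^2\delta Q_y^2.$$
For $|y|\le L$, both $U_y^{-1}\xi U_y$ and $U_y^{-1}D_\xi U_y$ are thus polynomials in $\xi,D_\xi$ with bounded coefficients. Consequently $\|\xi^iD_\xi^jU_ya\|_2\lesssim_{i,j}1$ whenever $a=O_\Sc(1)$. In other words, the operators $U_y$ are uniformly bounded on $\Sc$. Finally,
$$\frac{d}{dy}U_ya=2\pi i\,U_y(\xi^4-Q_y^2)a,$$
and the coefficients of the operator $\xi^4-Q_y^2$ are $O(L^{-2})$. Integration in $y$ finishes the proof.
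\end{proof}

\begin{lemma}
\label{twist}
Let $L\ge10$, and let $y\in\R^4$ with $|y|\le L$. There is $\kappa_y\in G$ satisfying \eqref{small} such that for $a=O_\Sc(1)$ and all $g\in X$
$$|\Theta_L(e(P_y)a,g)-\Theta_L(a,g\kappa_y)|\lesssim L^{-1}\Theta_L^*(g\kappa_y).$$
\end{lemma}
\begin{proof}
Define $r=1+O(L^{-2})$ by $r^{-3}=1+3y_3L^{-3}$, and let
$$\kappa_y=m(y_1/L,\,y_2/L^2)\,d(r)\,\nu(-y_4L^{-4}).$$
This element satisfies \eqref{small}. A direct computation gives
$$\pi(\kappa_y)^{-1}W_{L,\,e(P_y)a}=W_{L,\,U_{y_4}\tilde a},\qquad\tilde a(\xi)=r^{1/2}a(r\xi)\,e(y_4(r^4-1)\xi^4).$$
We have $\tilde a=a+O_\Sc(L^{-1})$. Lemma \ref{shear} then shows that $[U_{y_4}\tilde a-a]\lesssim L^{-1}$.
\end{proof}

\subsection{The induction on scales}

We first record the integrated form of Lemma \ref{twist}.

\begin{proposition}
\label{stable}
Let $L$ be sufficiently large.

(a) If $|y|\le L$ then $K(L)\lesssim\|\Theta_L(e(P_y)\chi_0,\cdot)\|_{(L)}$.

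(b) If $a=O_\Sc(1)$ then for all $y\in\R^4$
$$\|\Theta_L(e(P_y)a,\cdot)\|_{(L)}\lesssim(1+|y|L^{-1/2})^4K(L).$$
\end{proposition}
\begin{proof}
Let $|y|\le L$. By Lemma \ref{weight}(c), right translation by $\kappa_y$ changes $\|\cdot\|_{(L)}$ by a bounded factor. So Lemmas \ref{maximal} and \ref{twist} give (b) in this range. They also give
$$\|\Theta_L(e(P_y)\chi_0,\cdot)\|_{(L)}\ge(c-CL^{-1})K(L)$$
for some constants $c,C>0$. Since $K(L)$ is finite, (a) follows. If $|y|>L$ then $[e(P_y)a]\lesssim|y|^2\le(|y|L^{-1/2})^4$, and (b) follows from Lemma \ref{maximal}.
\end{proof}

We can now prove Theorem \ref{lattice}. Let $L$ be large, and put $B=L^{1/9}$ and $L'=L/B=B^8$. For fixed $g\in G$ and $|j|\le 3B$ let
$$f_j(g,y)=\theta\big(\pi(g)W_{L,\,e(P_y)\chi_0\chi(B\cdot-j)}\big).$$
Then $|\sum_jf_j(g,y)|=\Theta_L(e(P_y)\chi_0,g)$. By \eqref{height}, the functions $f_j(g,\cdot)$ are of the type considered in Lemma \ref{dec}.

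Write $P_y(\frac{\xi+j}B)=P_y(\frac jB)+P_{y^j}(\xi)$, so that $|y^j|\lesssim|y|$. By \eqref{slide},
$$|f_j(g,y)|=\Theta_{L'}\big(e(P_{y^j})a_j,\;g\tau(jL')\big),\qquad a_j(\xi)=\chi(\xi)\chi_0\Big(\frac{\xi+j}B\Big)=O_\Sc(1).$$
We apply Lemma \ref{dec} with $w_j=\rho_{L'}(g\tau(jL'))$, use Lemma \ref{weight}(b), and integrate over $g\in X$. By right invariance,
$$\int\|\Theta_L(e(P_y)\chi_0,\cdot)\|_{(L)}^{20}\,\omega_B(y)dy\lesssim_\epsilon B^\epsilon\sum_j\int\|\Theta_{L'}(e(P_{y^j})a_j,\cdot)\|_{(L')}^{20}\,\omega_B(y)dy.$$
Since $B^4\le L$, the left hand side is $\gtrsim K(L)^{20}$ by Proposition \ref{stable}(a). By Proposition \ref{stable}(b), each integral on the right is
$$\lesssim K(L')^{20}\int(1+|y|B^{-4})^{80}\omega_B(y)dy\lesssim K(L')^{20}.$$
We have proved that
$$K(L)^{20}\lesssim_\epsilon L^{\frac19+\epsilon}K(L^{8/9})^{20}.$$
By \eqref{apriori}, the infimum $\gamma_0$ of those $\gamma\ge0$ for which $K(L)^{20}\lesssim_\gamma L^\gamma$ is finite. The last inequality gives $\gamma_0\le\frac19+\frac89\gamma_0$, that is, $\gamma_0\le1$. In view of Lemma \ref{maximal}, this proves Theorem \ref{lattice}.

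\section{The proof of Theorem \ref{cubic}}
\label{sec:cubic}

We begin with a few elementary facts, which will also be used in the next section. The function $h_H$ has period one, and $h_H\sim h_{H'}$ if $H\sim H'$. The triangle inequality gives
\begin{equation}
\label{slow}
h_H(s')\le(1+H^2|s-s'|)\,h_H(s).
\end{equation}
If $h_H(s)>1$, the maximum in its definition is attained at some $1\le q\le H$ with $\|qs\|\le1/H$. Hence
\begin{equation}
\label{mean}
\int_0^1h_H(s)ds\le1+\sum_{1\le q\le H}\frac2H\log\Big(1+\frac Hq\Big)\lesssim1.
\end{equation}
By partial summation,
\begin{equation}
\label{abel}
F_N(\phi+\psi)\lesssim\Big(1+N\sup_{[-N,N]}|\psi'|\Big)F_N(\phi).
\end{equation}
Finally, for each finitely supported sequence $z_n$ and each interval $I$ of length at most $2N$,
\begin{equation}
\label{complete}
\Big|\sum_{n\in I}z_n\Big|\lesssim\int_0^1\Big|\sum_nz_ne(\alpha n)\Big|\min(N,\|\alpha\|^{-1})\,d\alpha.
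\end{equation}

We first prove Theorem \ref{cubic} for a weight with tails. For $E\ge10$ let
$$\tilde w_N(x)=\int_\R h_H(c_x''(v))(1+|v|/N)^{-E}dv,$$
and let $\Sigma=\T^2\times[H^{-3},2H^{-3}]$.

\begin{proposition}
\label{tails}
If $1\le H\le N$ then
$$H^3\int_\Sigma F_N(c_x)^{20}\,\tilde w_N(x)^{-9}dx\lesssim_{\epsilon,E}N^{1+\epsilon}(1+N^4H^{-6}).$$
\end{proposition}
\begin{proof}
The weight does not depend on $x_1$. By \eqref{complete} we may therefore replace $F_N(c_x)$ with
$$C(x)=\Big|\sum_n\chi_0(n/N)e(c_x(n))\Big|.$$
Let $L=N/H$ and $Z=\frac12\min(L^{-4},H^{-2})$. Take $0\le x_1,x_2<1$ and put $r=(3x_3)^{-1/3}$, so that $r\sim H$ and $r<H$. We consider the elements
$$g_x=m(x_1,x_2)d(r),\qquad g=g_x\tau(s)\nu(z),\qquad0\le s\le1/H,\quad0\le z\le Z.$$
With $\lambda=2x_2+2sr^{-2}=c_x''(rs)$ we have
\begin{equation}
\label{coords}
\bar g=\begin{pmatrix}r&2rz\\r\lambda&r^{-1}+2r\lambda z\end{pmatrix},\qquad g(0)=(rs,\;x_1+2x_2rs+s^2/r).
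\end{equation}

First, $C(x)=r^{1/2}\Theta_L(a,g_x)$ with $a(\xi)=\chi_0(r\xi/H)$. By \eqref{slide} and Lemma \ref{shear}, used with $y=-zL^4\in[-1,1]$, we have $W_{L,a}=\pi(\tau(s)\nu(z))W_{L,a'}$ for some $a'=O_\Sc(1)$. Thus $C(x)\lesssim H^{1/2}\Theta_L^*(g)$.

Second, formula \eqref{coords} with $z=0$ shows that $\hgt(g_x\tau(s))\sim h_H(c_x''(rs))$ for all real $s$. Together with Lemma \ref{weight} this gives $\rho_L(g)\lesssim\rho_L(g_x)\lesssim H^{-1}\tilde w_N(x)$. Therefore
\begin{equation}
\label{pointwise}
C(x)^{20}\,\tilde w_N(x)^{-9}\lesssim H\,\Theta_L^*(g)^{20}\rho_L(g)^{-9}.
\end{equation}

By \eqref{coords}, the map $(x,s,z)\mapsto g$ is injective. The Haar measure on $G$ is a multiple of the product of $|\bar g_{11}|^{-1}d\bar g_{11}d\bar g_{12}d\bar g_{21}$ and the Lebesgue measure in $g(0)$. Hence
$$dg\sim r^2\,dr\,dx_1dx_2\,ds\,dz\sim H^6\,dx\,ds\,dz.$$

We claim that each point of $X$ has only $O(1)$ representatives of the above form. Suppose that $g'=\gamma g$ with $\gamma\in\Gamma$. The upper right entry of $\bar\gamma$ is $2rr'(z'-z)$. This is an integer of modulus less than one, so it is zero. Then $\bar\gamma$ is lower triangular, which forces $r=r'$. Its lower left entry is $\lambda'-\lambda=O(1)$. Since $g(0)$ and $g'(0)$ are bounded, so is $\gamma(0)$. This proves the claim.

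We integrate \eqref{pointwise} over $x,s,z$ and apply Theorem \ref{lattice}. This gives
$$H^5Z\int_\Sigma C(x)^{20}\,\tilde w_N(x)^{-9}dx\lesssim_\epsilon HL^{1+\epsilon}\le N^{1+\epsilon}.$$
It remains to note that $(H^2Z)^{-1}\sim1+N^4H^{-6}$.
\end{proof}

To remove the tails, fix $0<\epsilon\le\frac15$. Take $E=2/\epsilon$ and $N'=N(N/H)^{-\epsilon}$, so that $H\le N'\le N$. Cover $[-N,N]$ by $O(N^\epsilon)$ intervals $[n-N',n+N']$ with integer centers $|n|\le N$. For each center $n$ we have $c_x(n+v)=c_x(n)+c_{x'}(v)$, where $x\mapsto x'$ is a measure preserving bijection of $\Sigma$.

The part of $\tilde w_{N'}(x')$ that comes from $|v|\le N$ is at most $w_N(c_x)$. By \eqref{slow}, the remaining part is
$$\lesssim h_H(c_x''(n))\int_N^\infty\frac vH\Big(\frac{N'}v\Big)^Edv\lesssim H\,h_H(c_x''(n))\lesssim w_N(c_x).$$
Thus $\tilde w_{N'}(x')\lesssim w_N(c_x)$. Since $F_N(c_x)$ is at most the sum of $F_{N'}(c_{x'})$ over the centers, Theorem \ref{cubic} follows from Proposition \ref{tails} applied with $N'$.

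\section{Logarithmic versus cubic phases}
\label{sec:log}

For $M\ge1$ and $\beta\in\R$ let
$$S_{M,\beta}(t)=M^{-1/2}\sum_{M\le n<2M}e(\beta n+t\log n).$$

\begin{theorem}
\label{poly}
Uniformly for $1\le M\le2T^{1/2}$ and $\beta\in\R$,
$$\int_T^{2T}|S_{M,\beta}(t)|^{20}dt\lesssim_\epsilon T^{3+\epsilon}.$$
\end{theorem}

We write $S=S_{M,\beta}$ and assume that $T$ is large. Short sums only need classical tools. If $M\le T^{1/3}\log T$, the fourth derivative test of van der Corput \cite[Theorem 5.13]{Ti} gives, for $T\le t\le 2T$,
$$|S(t)|\lesssim M^{1/2}(T/M^4)^{1/14}+M^{1/4}(T/M^4)^{-1/14}\lesssim_\epsilon T^{1/7+\epsilon}.$$
The mean value theorem for Dirichlet polynomials, applied to $S^3$, gives $\int_T^{2T}|S|^6\lesssim_\epsilon T^{1+\epsilon}$. These two bounds prove the theorem in this range.

From now on we assume that $M>T^{1/3}\log T$, and we define the weights $w_N$ with
$$H=MT^{-1/3}.$$

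Here is the numerology. We place $S$ in the family of sums with phases $\alpha_1n+\alpha_2n^2+t\log(n+u)$, where $(\alpha_1,\alpha_2)\in\T^2$, $t\sim T$ and $u\sim M$ is real. This family splits into $M^3T^2$ cells on which the sum is essentially constant. Because of the integer shifts $u$, each large value of $S$ occupies $M$ cells. Decoupling in $L^{20}$ reduces the average over the family to the average of cubic sums of length $MT^{-1/4}$, for which Theorem \ref{cubic} loses a factor $T/M^2$. The total is $M^2T^2\cdot T/M^2=T^3$.

\subsection{A family that is closed under shifts}

Let $x\in\T^2\times(0,\infty)\times(-\infty,0)$. Its parameters $t,u>0$ are defined by
$$x_3=\frac t{3u^3},\qquad x_4=-\frac t{4u^4}.$$
Let
$$\phi_x(v)=x_1v+x_2v^2+t\Big(\log\Big(1+\frac vu\Big)-\frac vu+\frac{v^2}{2u^2}\Big)=P_x(v)+tR(v/u).$$
Here $R$ is analytic near the origin and vanishes there to order five. The quantities $F_N(\phi_x)$ and $w_N(\phi_x)$ do not depend on the choice of real representatives for $x_1,x_2$. We note that
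\begin{equation}
\label{jac}
dx=\frac t{12u^8}\,dx_1dx_2\,dt\,du.
\end{equation}
For $\Lambda\ge2$ let $\Omega(\Lambda)$ be the set of those $x$ for which $t/T$ and $u/M$ lie in $[\Lambda^{-1},\Lambda]$.

If $n$ is an integer with $|n|\le u/2$, then
\begin{equation}
\label{shift}
\phi_x(n+v)=\phi_x(n)+\phi_{x^n}(v).
\end{equation}
The point $x^n$ has parameters $(t,u+n)$. Its first two coordinates differ from $x_1+2nx_2$ and $x_2$ by functions of $t,u$ and $n$. Thus, if $|n|\le\frac M{2\Lambda}$, the map $x\mapsto x^n$ sends $\Omega(\Lambda)$ injectively into $\Omega(2\Lambda)$, with Jacobian $\sim1$.

Fix an integer $k\ge100$, and let
$$B=T^{\frac1{4k}},\qquad N_i=MB^{-i}\quad(0\le i\le k).$$
Then $N_i\ge N_k=MT^{-1/4}=HT^{1/12}$. Only values of $\Lambda$ bounded in terms of $k$ will occur, and from now on all constants may depend on $k$. For $y\in\R^4$ define
$$I_i(\Lambda,y)=\int_{\Omega(\Lambda)}F_{N_i}\big(\phi_x+P_y(\cdot/N_i)\big)^{20}\,w_{N_i}(\phi_x)^{-9}\,dx.$$
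The following lemma plays the role of Proposition \ref{stable}.

\begin{lemma}
\label{logstable}
Let $8\le i\le k-3$.

(a) If $|y|\le B^8$ then $I_i(\Lambda,0)\lesssim I_i(2\Lambda,y)$.

(b) For all $y\in\R^4$ we have $I_i(\Lambda,y)\lesssim(1+|y|B^{-4})^{40}I_i(2\Lambda,0)$.
\end{lemma}
\begin{proof}
Write $N=N_i$. Let $|y|\le B^8$ and $x'=x+(y_1N^{-1},\ldots,y_4N^{-4})$. Suppose that one of the points $x,x'$ is in $\Omega(\Lambda)$. Then their last two coordinates differ by relative amounts $O(\eta)$, where
$$\eta=\frac{B^8M^4}{TN^4}=B^{8+4i-4k}\le B^{-4}.$$
The same holds for their parameters $(t,u)$ and $(t',u')$. In particular, the other point is in $\Omega(2\Lambda)$. The function
$$\psi(v)=\phi_{x'}(v)-\phi_x(v)-P_y(v/N)=t'R(v/u')-tR(v/u)$$
satisfies, for $|v|\le2N$,
$$N|\psi'(v)|+N^2|\psi''(v)|\lesssim\eta\,T(N/M)^5=B^{8-i}\le1.$$
So \eqref{abel} gives $F_N(\phi_x+P_y(\cdot/N))\sim F_N(\phi_{x'})$. Also, $|\phi_{x'}''-\phi_x''|\lesssim B^8N^{-2}\le H^{-2}$ on $[-2N,2N]$, and \eqref{slow} gives $w_N(\phi_x)\sim w_N(\phi_{x'})$. As $x\mapsto x'$ is a translation, this proves (a), and also (b) for $|y|\le B^8$.

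If $|y|>B^8$, then \eqref{abel} gives $I_i(\Lambda,y)\lesssim|y|^{20}I_i(\Lambda,0)$. This suffices, since $|y|\le(|y|B^{-4})^2$.
\end{proof}

\begin{proposition}
\label{step}
If $8\le i\le k-4$ then $I_i(\Lambda,0)\lesssim_\epsilon B^{1+\epsilon}I_{i+1}(8\Lambda,0)$.
\end{proposition}
\begin{proof}
Write $N=N_i$ and $N'=N_{i+1}$. For $|j|\le3B$ let $J_j$ be the set of integers $n\in[-N,N]$ with $-\frac12\le\frac n{N'}-j<\frac12$, and let
$$f_j(x,y)=\sum_{n\in J_j}e\big(\phi_x(n)+P_y(n/N)\big).$$
We only keep those $j$ for which $J_j$ is not empty. Neither $\Omega(2\Lambda)$ nor the weight is affected by translations in $x_1$. Hence Lemma \ref{logstable}(a) and \eqref{complete} give
\begin{equation}
\label{beforedec}
I_i(\Lambda,0)\lesssim(\log T)^{20}\int_{\Omega(2\Lambda)}w_N(\phi_x)^{-9}\int\Big|\sum_jf_j(x,y)\Big|^{20}\omega_B(y)\,dy\,dx.
\end{equation}
Choose $n_j\in J_j$. By \eqref{shift},
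$$|f_j(x,y)|\le F_{N'}\big(\phi_{x^{n_j}}+P_{y^j}(\cdot/N')\big),$$
where $y^j$ does not depend on $x$ and $|y^j|\lesssim|y|$. The intervals $[n_j-2N',n_j+2N']$ lie in $[-2N,2N]$ and have bounded overlap. So the numbers $w_j=w_{N'}(\phi_{x^{n_j}})$ satisfy $\sum_jw_j\lesssim w_N(\phi_x)$.

For each $x$ we apply Lemma \ref{dec} with these $w_j$ to the inner integral in \eqref{beforedec}. In the $j$th term we then change variables to $x^{n_j}$. The result is
$$I_i(\Lambda,0)\lesssim_\epsilon B^\epsilon\sum_j\int I_{i+1}(4\Lambda,y^j)\,\omega_B(y)dy.$$
Lemma \ref{logstable}(b) completes the proof.
\end{proof}

\subsection{The proof of Theorem \ref{poly}}

We first treat the last scale $N=N_{k-3}=B^3MT^{-1/4}$. Let $x\in\Omega(\Lambda)$, and let $c_x$ be the cubic polynomial with coefficients $x_1,x_2,x_3$. On $[-2N,2N]$, the difference $\psi=\phi_x-c_x$ satisfies
$$N|\psi'|+N^2|\psi''|\lesssim T(N/M)^4=B^{12}.$$
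Since $B^{12}N^{-2}\le H^{-2}$, we get from \eqref{abel} and \eqref{slow} that
$$F_N(\phi_x)\lesssim B^{12}F_N(c_x),\qquad w_N(\phi_x)\sim w_N(c_x).$$
The variable $x_4$ ranges over an interval of length $O(TM^{-4})$. The range of $x_3$ is covered by $O(1)$ intervals $[H_1^{-3},2H_1^{-3}]$ with $H_1\sim H$. As $H>\log T$, we have $1\le H_1\le N$. Moreover,
$$H^{-3}=TM^{-3},\qquad N^4H^{-6}=B^{12}TM^{-2}\gtrsim1.$$
Theorem \ref{cubic} now gives
$$I_{k-3}(\Lambda,0)\lesssim_\epsilon B^{240}\cdot\frac T{M^4}\cdot\frac T{M^3}\cdot N^{1+\epsilon}\cdot\frac{B^{12}T}{M^2}.$$
Iterating Proposition \ref{step} from $i=8$ to $i=k-4$ costs a factor $O_\epsilon(T^\epsilon N_8/N)$. Since $N_8\le M$, we obtain
\begin{equation}
\label{top}
I_8(4,0)\lesssim_\epsilon B^{252}\,T^{3+\epsilon}M^{-8}.
\end{equation}

It remains to relate $I_8(4,0)$ to $S$. Now let $N=N_8$. For an integer $l\in[M/2,3M]$ put $\psi_{t,l}(v)=\beta v+t\log(1+v/l)$. Each integer in $[M,2M)$ lies in exactly $2\lfloor N\rfloor+1$ of the intervals $[l-N,l+N]$. Therefore $M^{1/2}|S(t)|\le N^{-1}\sum_lF_N(\psi_{t,l})$, and by H\"older's inequality
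\begin{equation}
\label{shifts}
|S(t)|^{20}\lesssim B^{160}M^{-11}\sum_lF_N(\psi_{t,l})^{20}.
\end{equation}
Let $\Omega_l$ be the set of those $x$ for which
$$T\le t\le2T,\quad|u-l|\le\frac MT,\quad\Big\|x_1-\beta-\frac tu\Big\|\le\frac1M,\quad\Big\|x_2+\frac t{2u^2}\Big\|\le\frac1{M^2}.$$
These sets are pairwise disjoint subsets of $\Omega(4)$. If $x\in\Omega_l$ then, for suitable representatives of $x_1$ and $x_2$, the derivative of $\phi_x-\psi_{t,l}$ is $O(1/M)$ on $[-N,N]$. So $F_N(\psi_{t,l})\lesssim F_N(\phi_x)$. For fixed $t$, integrating the density in \eqref{jac} over the admissible $x_1,x_2,u$ gives $\sim M^{-10}$. Thus
\begin{equation}
\label{cells}
\sum_l\int_T^{2T}F_N(\psi_{t,l})^{20}dt\lesssim M^{10}\int_{\Omega(4)}F_N(\phi_x)^{20}dx.
\end{equation}
Finally, for $x\in\Omega(4)$ we have $\phi_x'''\sim H^{-3}$ on $[-2N,2N]$. The substitution $s=\phi_x''(v)$ and \eqref{mean} show that
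$$w_N(\phi_x)\lesssim N+H^3\lesssim M,$$
because $H^3=M^3/T\le4M$. So the last integral in \eqref{cells} is $\lesssim M^9I_8(4,0)$. Combining \eqref{top}, \eqref{shifts} and \eqref{cells} we find
$$\int_T^{2T}|S(t)|^{20}dt\lesssim B^{160}M^8I_8(4,0)\lesssim_\epsilon B^{412}\,T^{3+\epsilon}.$$
Since $B=T^{\frac1{4k}}$ and $k$ may be taken as large as we wish, Theorem \ref{poly} follows.

\section{The moments of the zeta function}
\label{sec:zeta}

Let $\frac12\le\sigma\le\frac34$ and $T\le t\le2T$. The approximate functional equation \cite[Theorem 4.15]{Ti} gives
$$|\zeta(\sigma+2\pi it)|\lesssim1+\Big|\sum_{n\le\sqrt t}n^{-\sigma}e(t\log n)\Big|+t^{\frac12-\sigma}\Big|\sum_{n\le\sqrt t}n^{\sigma-1}e(t\log n)\Big|.$$
We split the sums dyadically, and use partial summation and \eqref{complete}. For each $A\ge1$ this leads to
\begin{equation}
\label{afe}
\int_T^{2T}|\zeta(\sigma+2\pi it)|^Adt\lesssim_\epsilon T+T^\epsilon\sup_{M\le2T^{1/2},\;\beta}M^{-A(\sigma-\frac12)}\int_T^{2T}|S_{M,\beta}(t)|^Adt.
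\end{equation}
Taking $\sigma=\frac12$ and $A=20$, we see that Theorem \ref{main} follows from Theorem \ref{poly}.

\medskip

We turn to Corollary \ref{cor}. Part (a) follows from Theorem \ref{main} and the fourth moment by H\"older's inequality. Part (b) follows from Theorem \ref{main} and the standard inequality \cite[Lemma 7.1]{Iv}
$$|\zeta(\tfrac12+it)|^{20}\lesssim\log t\Big(1+\int_{|v|\le\log^2t}|\zeta(\tfrac12+it+iv)|^{20}dv\Big).$$

For (c) we use Huxley's large values theorem \cite{Hu1}. It says that if $N\lesssim T$ and $|b_n|\le1$, then the set of $t\in[T,2T]$ with $|\sum_{N\le n\le4N}b_ne(t\log n)|\ge W$ has measure $O_\epsilon(T^\epsilon(N^2W^{-2}+TN^4W^{-6}))$.

Let $S=S_{M,\beta}$ with $M\le2T^{1/2}$, and let $\mu(V)$ be the measure of the set of $t\in[T,2T]$ with $|S(t)|\ge V$. We apply the mean value theorem and Huxley's theorem to $S^2$, using the divisor bound, and we apply Theorem \ref{poly} to $S$. This gives
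\begin{align*}
T^{-\epsilon}\mu(V)&\lesssim_\epsilon\min\big(TV^{-4},\;M^2V^{-4}+TM^2V^{-12},\;T^3V^{-20}\big)\\
&\le(TV^{-4})^{\frac13}(TM^2V^{-12})^{\frac23}+(M^2V^{-4})^{\frac23}(T^3V^{-20})^{\frac13}\\
&=2TM^{4/3}V^{-28/3}.
\end{align*}
Hence the estimate
$$\int_T^{2T}|S(t)|^Adt\lesssim_\epsilon T^{1+\epsilon}M^{\frac A4-1}$$
holds for $A=\frac{28}3$. It also holds for $A=4$, and so for all intermediate $A$. Inserting it in \eqref{afe} with $\sigma=\frac34-\frac1A$ proves the moment bound in (c). The statement about $d_9$ follows from the case $A=9$ by the usual application of Perron's formula, see \cite[Chapter 13]{Iv}.

\section{Some remarks on the exponent twenty}

Neither term in Theorem \ref{cubic} can be dropped. The mean value of $F_N(c_x)^2$ over $\Sigma$ is $\gtrsim N$, and that of $w_N(c_x)$ is $\lesssim N$ by \eqref{mean}. By H\"older's inequality, the left hand side in Theorem \ref{cubic} is therefore $\gtrsim N$. Next take $H=1$. Then $w_N\sim N$, and $F_N(c_x)\sim N$ on a set of measure $\gtrsim N^{-6}$. This set contributes at least a multiple of $N^{20-9-6}=N^5$, which is the second term.

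The last example also shows that Theorem \ref{lattice} has the largest possible exponent. Suppose that $\int_X(\Theta_L^*)^p\rho_L^{1-p/2}\lesssim_\epsilon L^{1+\epsilon}$ for some $p\ge2$. The proof of Proposition \ref{tails} with $H=1$ would then give $\int_\Sigma F_N(c_x)^pdx\lesssim_\epsilon N^{\frac p2+4+\epsilon}$. Since this integral is $\gtrsim N^{p-6}$, we must have $p\le20$. So any further progress towards the Lindel\"of hypothesis along these lines will need more than a larger exponent in Theorem \ref{lattice}.

\medskip

Theorem \ref{main} says nothing new about the values $V\le T^{1/8}$, and by itself it does not improve the sixth moment. It does, however, turn any saving in the sixth moment into a saving in the twelfth. By H\"older's inequality $\M_{12}\le\M_6^{4/7}\M_{20}^{3/7}$. So a bound $\M_6(T)\lesssim T^{\frac54-\delta}$ implies
$$\M_{12}(T)\lesssim_\epsilon T^{2-\frac{4\delta}7+\epsilon}.$$
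For recent work on the sixth moment and on the relevant large value estimates, we refer to de Faveri and Pandey \cite{dFP}.

\end{document}
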